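\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newcommand{\e}{\mathrm{e}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks

\title{The sharp threshold for Bose--Einstein condensation in the interacting Kac--Luttinger model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider the ground state of $N$ bosons among Poissonian hard balls in dimension $d\ge2$, with repulsive pair potential $v_N=\kappa_NV$ and $\kappa_N\to0$. Let $g\in[0,\infty]$ be the limit of an explicit multiple of $N\|v_N\|_1(\ln N)^{2/d}$. For $g<\infty$, the occupation fractions converge in law to the lengths of the pieces into which a Poisson process of intensity $g$ cuts the unit interval. In particular, complete condensation has probability $\e^{-g}$. For $g=\infty$, no one-particle state is macroscopically occupied. The lower bound $\e^{-g}$ holds for all repulsive potentials, including hard cores. We also prove Poisson statistics for the lowest one-particle eigenvalues, which confirms the order of the spectral gap predicted by Sznitman.
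\end{abstract}

\section{Introduction}

A gas of $N$ bosons exhibits Bose--Einstein condensation (BEC) if its one-particle density matrix has an eigenvalue of order $N$. The condensation is complete if this eigenvalue is $N-o(N)$. In a fixed trap, complete BEC is known in mean-field and Gross--Pitaevskii limits \cite{GS,LS}. In a random environment the low-lying one-particle states live in rare, distant regions that are free of impurities, and repulsion pushes particles out of the best region into the others. One then expects a fragmented phase, often called a Lifshitz glass \cite{Lug,FNP}. This competition has been studied rigorously for the Gross--Pitaevskii functional \cite{KM} and in one dimension \cite{SYZ}.

In the model of Kac and Luttinger \cite{KL}, the impurities are hard balls centered at the points of a Poisson process in $\RR^d$. Sznitman \cite{Szn23} proved that the one-particle spectral gap is at least of order $(\ln N)^{-1-2/d}$ in probability, and he predicted that this is its true order. Using his bound, Boccato, Kerner and Pechmann \cite{BKP} proved complete BEC in probability for positive-definite pair potentials with $\|v_N\|_1\ll N^{-1}(\ln N)^{-2/d}$ and $v_N(0)\ll(\ln N)^{-1-2/d}$. If $\|v_N\|_1$ is a small multiple of $N^{-1}(\ln N)^{-2/d}$, they obtain complete BEC with probability close to one. Together with Spitzer \cite{BKPS}, they recently removed positive definiteness and the condition on $v_N(0)$ from the first statement, and from the second at the price of completeness. They also showed that strong interactions exclude condensation into sufficiently localized states (see also \cite{KP}), and gave an example of type-III condensation. These results leave open whether $N^{-1}(\ln N)^{-2/d}$ is the true threshold and what happens at this scale. They also leave open whether, above it, a condensate can survive by spreading coherently over many regions.

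We answer these questions for potentials $v_N=\kappa_NV$ of fixed shape, with $\kappa_N\to0$ at any rate. Suppose that $c_*N\|v_N\|_1(\ln N)^{2/d}\to g$, where $c_*$ is the constant in \eqref{eq:g}. Our main result, Theorem~\ref{thm:main}, states the following. If $g<\infty$, the eigenvalues of the one-particle density matrix, divided by $N$, converge in law to the ranked lengths of the pieces into which a Poisson process of intensity $g$ cuts $[0,1]$. If $g=\infty$, the largest eigenvalue is $o(N)$. Hence complete BEC in probability holds if and only if $g=0$. It makes no difference whether the space between the obstacles percolates. For arbitrary repulsive potentials, including hard spheres, Theorem~\ref{thm:bec} gives complete BEC with probability at least $\e^{-g}$, with a scattering energy in place of $\|v_N\|_1$.

The proof has two new ingredients. The first is a Poisson limit theorem for the lowest one-particle eigenvalues. Such theorems are known for other random potentials \cite{BK}. Ours rests on a local and asymptotically exact version of the dilation of the Poisson cloud introduced in \cite{Szn23}. The second is a Wegner-type estimate for the energy needed to add one particle to a region that already holds many. It implies that distant regions are almost never in resonance, so that there is no coherence between them.

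Section~\ref{sec:model} describes the model. Section~\ref{sec:one} treats the one-particle spectrum and Section~\ref{sec:add} the addition energies. We prove condensation in Section~\ref{sec:bec} and the main theorem in Section~\ref{sec:frag}.

\section{The model}\label{sec:model}

\subsection{The underlying random model}

Let $d\ge2$, let $\omega\subset\RR^d$ be a Poisson point process of intensity $\nu>0$, and fix $r,\rho>0$. For a bounded open set $O$ put $O^\omega=O\setminus\bigcup_{x\in\omega}\overline{B_r(x)}$. We write $\lambda(O)=\lambda_1(O)\le\lambda_2(O)\le\dots$ for the Dirichlet eigenvalues of $-\Delta$ on $O^\omega$, and we extend functions on $O^\omega$ by zero. The gas is confined to $\Lambda_N^\omega$, where $\Lambda_N$ is the centered open cube of volume $N/\rho$. Let $e_N^k=\lambda_k(\Lambda_N)$, with normalized eigenfunctions $\phi_N^k$.

The integrated density of states is the limit along cubes
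\[
\cN(t)=\lim_{D\uparrow\RR^d}|D|^{-1}\,\EE\,\#\{k:\lambda_k(D)\le t\}.
\]
By superadditivity, every cube $D$ satisfies
\begin{equation}\label{eq:super}
\PP(\lambda(D)\le t)\le\EE\,\#\{k:\lambda_k(D)\le t\}\le|D|\,\cN(t).
\end{equation}
We denote by $\omega_d$, $\lambda_*$ and $\varphi$ the volume, the lowest Dirichlet eigenvalue and the positive normalized ground state of the unit ball.

\subsection{The many-particle Hamiltonian}

Let $v=v_N:\RR^d\to[0,\infty]$ be even and measurable. For $n\le N$ we define
\[
H_n=-\sum_{j=1}^n\Delta_j+\sum_{1\le i<j\le n}v(x_i-x_j)
\]
as a quadratic form on the symmetric functions in $H_0^1((\Lambda_N^\omega)^n)$. Its ground state energy is $E_n$, with $E_0=0$, and we call $\mu_n=E_n-E_{n-1}$ the \emph{addition energy}. We write $E_n(O)$ and $\mu_n(O)$ when $\Lambda_N$ is replaced by $O$. Dropping the symmetry constraint does not change $E_n$, because replacing $\Psi$ by the square root of the symmetrization of $|\Psi|^2$ does not increase the energy.

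For a normalized ground state of $H_n$, let $\gamma$ be its one-particle density matrix, with $\tr\gamma=n$, and let $\varrho(x)=\gamma(x,x)$. For $n=N$ we write $\gamma_N$, and $n_N^1\ge n_N^2\ge\dots$ are its eigenvalues. Our results hold for every measurable choice of ground state. We set $\gamma_N=0$ if there is no state of finite energy.

Put
\begin{equation}\label{eq:g}
c_*=\frac{d\,\|\varphi\|_4^4}{2\lambda_*}(\nu\omega_d)^{1-2/d},\qquad g_N=c_*N\|v_N\|_1(\ln N)^{2/d}.
\end{equation}
For the main theorem we assume
\begin{itemize}
\item[(V)] $v_N=\kappa_NV$ with $0<\kappa_N\to0$, where $V\ge0$ is even, bounded, supported in a ball $B_{r_0}(0)$, and bounded below by a positive constant near the origin.
\end{itemize}
For general potentials we measure the strength by
\begin{equation}\label{eq:alpha}
\alpha(v)=\inf_f\int_{\RR^d}\big(2|\nabla f|^2+vf^2+1-f^2\big),
\end{equation}
where $f$ runs over the even Lipschitz functions with values in $[0,1]$.

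\begin{remark}
Taking $f=1$ gives $\alpha(v)\le\|v\|_1$. For hard spheres of diameter $a\to0$ in $d=3$, the choice $f=\min\{1,(1-a/|x|)_+/(1-\sqrt a)\}$ gives $\alpha(v)\le(8\pi+o(1))a$.
\end{remark}

\begin{remark}
The constants $c,C>0$ may change from line to line. They depend only on the fixed parameters of the model and on quantities declared fixed. We write $a\sim b$ if $a/b\to1$, and $a\asymp b$ if $cb\le a\le Cb$. The norm $\|\cdot\|$ is the $L^2$ norm or the operator norm.
\end{remark}

We use the following known facts. Here $O$ is a bounded open set without obstacles, and $\lambda$ is its lowest Dirichlet eigenvalue.
\begin{itemize}
\item[(F1)] A normalized ground state of $O$ is bounded by $C\lambda^{d/4}$ \cite[Lemma 1.1]{Szn23}.
\item[(F2)] $\lambda|O|^{2/d}\ge\lambda_*\omega_d^{2/d}(1+cA^2)$, where $A=\inf|O\triangle B|/|O|$ over the balls $B$ with $|B|=|O|$ \cite{BDV}.
\item[(F3)] The solution $T\in H^1_0(O)$ of $-\Delta T=1$ is bounded by $C/\lambda$ \cite{BC}.
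\end{itemize}
We also use the IMS localization formula, and the related identity
\begin{equation}\label{eq:gsr}
\langle F\Psi,(H-E)F\Psi\rangle=\int|\nabla F|^2|\Psi|^2,
\end{equation}
valid for an eigenfunction $H\Psi=E\Psi$ of a Schr\"odinger operator and a real bounded Lipschitz function $F$.

\section{The bottom of the one-particle spectrum}\label{sec:one}

Let $R\to\infty$ be a parameter, to be thought of as the radius of a region without obstacles. Set
\[
\tau=\lambda_*R^{-2},\qquad w=\nu\omega_dR^d,\qquad\delta=\frac{2\tau}{dw}\asymp R^{-2-d},\qquad\ell=R^{d+3},
\]
and $\varphi_z(x)=R^{-d/2}\varphi((x-z)/R)$. A \emph{box} is an open cube with side between $\ell$ and $40\ell$. Emptying a ball of radius $R+r$ shows that every box $D$ satisfies
\[
\PP(\lambda(D)\le\tau)\ge\pi_R:=\e^{-\nu\omega_d(R+r)^d}=\e^{-w-o(w)}.
\]

Fix a smooth function $\chi$ that equals $1$ on $[0,3]$ and $0$ on $[4,\infty)$. Let $\Phi^y_s$ be the flow of the vector field $X_y(x)=\chi(|x-y|/R)(x-y)$. Writing out the Poisson law in $B_{4R}(y)$ and changing variables gives, for every event $A$,
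\begin{equation}\label{eq:cov}
\PP(\Phi^y_s(A))=\EE\Big[1_A\prod_{x\in\omega}\det(\Phi_s^y)'(x)\Big].
\end{equation}

Our first lemma describes a box with a low eigenvalue. Its proof is a simple form of the coarse graining developed in \cite{Szn98}.

\begin{lemma}\label{lem:reg}
For every box $D$ there is an event ``$D$ is regular'', depending only on the points within distance $10R$ of $D$, such that for large $R$
\begin{equation}\label{eq:irr}
\PP\big(\lambda(D)\le(1+R^{-1})\tau,\ D\text{ not regular}\big)+\PP\big(\lambda_2(D)\le2^{1/d}\tau\big)\le\e^{-R}\pi_R.
\end{equation}
The following holds uniformly on this event, where $\phi\ge0$ is the normalized ground state of $D^\omega$.
\begin{enumerate}[(a)]
\item $\lambda(D)\sim\tau$ and $\lambda_2(D)>2^{1/d}\tau$. The lowest eigenvalue remains at least $\tau/2$ if $r$ is replaced by $r/2$.
\item There is a \emph{center} $z\in\ZZ^d$ with $\|\phi-\varphi_z\|+R\|\nabla(\phi-\varphi_z)\|=o(1)$. For each fixed $L$, the points of $B_R(z)$ within distance $L$ of $\omega$ have total volume $o(R^d)$.
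\item If $y\in\ZZ^d$, $|y-z|\le R$ and $|s|\le CR^{-d}$, then $\prod_{x\in\omega}\det(\Phi_s^y)'(x)=\e^{-sdw+o(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide $\RR^d$ into cubic cells of side $b=R^{1/(d+2)}$. Let $\cE$ be the union of the cells that meet $D$ and contain no point of $\omega$. Fix a small $\eta>0$, let $y$ run over the points of $\ZZ^d$ within distance $3R$ of $D$, and consider three events:
\begin{enumerate}[(1)]
\item $|\cE|>(1+\eta)\omega_dR^d$;
\item $1-\eta^3\le|\cE|/(\omega_dR^d)\le1+\eta$, and $|\sum_{x\in\omega}\dv X_y(x)+\nu\int_\cE\dv X_y|>\eta R^d$ for some $y$;
\item some ball $B_{4R}(y)$ contains more than $R^{d+1}$ points.
\end{enumerate}
There are $\exp(O(R^db^{-d}\ln R))=\e^{o(w)}$ unions $S$ of cells meeting $D$ with $|S|\le3\omega_dR^d$. Each is empty with probability $\e^{-\nu|S|}$. Given that $S$ is empty, the sum in (2) has mean $-\nu\int_S\dv X_y$, since $\int\dv X_y=0$. By Chernoff's bound it deviates by $\eta R^d$ with probability at most $2\e^{-c\eta^2R^d}$. Hence each of the three events has probability at most $\e^{-(1+c_\eta)w}$, with $c_\eta>0$. As $w\gg R$, we may let $\eta=\eta(R)\to0$ so slowly that $\eta^3\gg R^{-1/4}$ and that their union has probability at most $\e^{-R}\pi_R/2$. We call $D$ regular if $\lambda(D)\le(1+R^{-1})\tau$ and none of them occurs.

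Assume that (1) fails. Let $u\ge0$ be a normalized function in $H^1_0(D)$ that vanishes on the balls $B_{r/2}(x)$, $x\in\omega$, and satisfies $\|\nabla u\|^2\le2\tau$. In a cell containing a point of $\omega$, the function $u$ vanishes on a set of volume at least $c$. Poincar\'e's inequality therefore gives $\int_{\cE^c}u^2\le Cb^{d+2}\|\nabla u\|^2\le C/R$. With $t=R^{-d/2-1/4}$, it follows that
\[
|\{u>t\}\setminus\cE|\le CR^{d-1/2},\qquad\|u-(u-t)_+\|^2\le CR^{-1/2}.
\]
The Faber--Krahn inequality for $(u-t)_+$ then yields
\begin{equation}\label{eq:fk}
|\{u>t\}\cap\cE|\ge(1-CR^{-1/4})\,\omega_dR^d\,\big(\tau/\|\nabla u\|^2\big)^{d/2}.
\end{equation}
Thus the lowest eigenvalue is at least $(1-o(1))\tau$, even with radius $r/2$. There are two nonnegative functions with disjoint supports and Rayleigh quotients at most $\lambda_2(D)$. Indeed, take the positive and negative parts of a second eigenfunction or, if it has one sign, the first two eigenfunctions. Applying \eqref{eq:fk} to both shows that $\lambda_2(D)>2^{1/d}\tau$. This proves \eqref{eq:irr} and (a).

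Now let $D$ be regular and take $u=\phi$. The open set $\{\phi>t\}$ differs from $\cE$ by a set of volume $o(R^d)$. It has volume $(1+o(1))\omega_dR^d$ and lowest eigenvalue at most $(1+o(1))\tau$. By (F2), $|\cE\triangle B_R(z)|=o(R^d)$ for some $z\in\ZZ^d$. Since $b\to\infty$, this gives the second claim in (b). By (F1), the mass of $\phi$ outside $B_R(z)$ is $o(1)$. So the functions $R^{d/2}\phi(z+R\,\cdot)$ are bounded in $H^1$ and precompact in $L^2$. Every limit point is normalized, vanishes outside the unit ball, and has energy at most $\lambda_*$. It therefore equals $\varphi$, and the convergence is strong in $H^1$.

Finally, $\ln\det(\Phi_s^y)'=s\dv X_y+O(s^2)$, and $\dv X_y=d$ on $B_R(z)$. By \eqref{eq:fk} the volume condition in (2) holds. As (2) and (3) fail, the logarithm of the product in (c) equals $-sdw+o(|s|R^d)+O(s^2R^{d+1})$.
\end{proof}

The flow moves the centers of the obstacles but does not change their radius. The next lemma shows that it nevertheless acts on the lowest eigenvalue like an exact dilation.

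\begin{lemma}\label{lem:def}
Let $D$ be regular with center $z$, and let $|y-z|\le R$ and $|s|\le CR^{-d}$. Put $\Phi=\Phi^y_s$ and $\omega_s=\Phi(\omega)$.
\begin{enumerate}[(a)]
\item There is a normalized $f\in H_0^1(\Phi(D)^{\omega_s})$ with $\|f-\varphi_z\|=o(1)$ and
\[
\|\nabla f\|^2\le(1-2s)\lambda(D)+o(|s|\tau).
\]
\item Let $G_O$ be the inverse of the Dirichlet Laplacian on $O$, extended by zero. If $B_{4R}(y)\subset D$, then $\|G_{D^{\omega_s}}-G_{D^\omega}\|\le C|s|/\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\Phi'-1|\le C|s|$ and $|\Phi(x)-x|\le C|s|R$. Let $\beta=C|s|$ with $C$ large, and let $O_\pm$ be the set $D^\omega$ formed with radius $r\pm\beta$. Then
\begin{equation}\label{eq:sand}
\Phi(O_+)\subset\Phi(D)^{\omega_s}\subset\Phi(O_-).
\end{equation}
We use a barrier estimate. Suppose that a continuous function $u\ge0$ vanishes on $B_{r-\beta}(x)$, and that $u\le S$ and $-\Delta u\le S$ on $B_{2r}(x)$. Comparison with a radial function on the annulus gives $u\le C\beta S$ on $B_{r+\beta}(x)$. Our sets satisfy an exterior cone condition. So their ground states and the functions in (F3), extended by zero, are continuous subsolutions on $\RR^d$.

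(a) Write $\lambda=\lambda(D)$. For each unit lattice cube $q$ that meets $\omega$, let $\hat q$ be the concentric cube of side $1+6r$. Let $\chi_q$ be a translate of a fixed Lipschitz bump function, supported in $\hat q$ and equal to $1$ within distance $2r$ of $q$. Put $m=C\sum_q\|\phi\|_{L^2(\hat q)}\chi_q$. For $C$ large, the mean value inequality for subsolutions and the barrier estimate give $\phi\le\beta m$ on $\bigcup_{x\in\omega}B_{r+\beta}(x)$. Each $\hat q$ contains an obstacle, so Poincar\'e's inequality and Lemma~\ref{lem:reg}(b) give
\[
\|m\|_{H^1}^2\le C\sum_q\int_{\hat q}\phi^2\le C\int_{\bigcup\hat q}|\nabla\phi|^2=o(\tau).
\]
Let $\psi=\min(\phi,\beta m)$, so that $\tilde\phi=\phi-\psi\in H_0^1(O_+)$. Testing $-\Delta\phi=\lambda\phi$ with $\psi$ gives
\[
\int_{\{\phi\le\beta m\}}|\nabla\phi|^2\le\beta\lambda\|m\|+\beta\sqrt\lambda\,\|\nabla m\|,
\]
and hence $\|\nabla\psi\|^2=o(\beta\tau)$. The eigenvalue equation also gives
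\[
\|\nabla\tilde\phi\|^2-\lambda\|\tilde\phi\|^2=\|\nabla\psi\|^2-\lambda\|\psi\|^2\le o(\beta\tau).
\]
Let $f$ be the normalization of $\tilde\phi\circ\Phi^{-1}$. On $B_{5R/2}(y)$ the map $\Phi$ is the dilation by $\e^s$. Outside this ball its distortion is $O(|s|)$, and by Lemma~\ref{lem:reg}(b) only a fraction $o(1)$ of $\|\tilde\phi\|^2$ and of $\|\nabla\tilde\phi\|^2$ lies there. So the Rayleigh quotient is multiplied by $\e^{-2s}+o(|s|)$, which proves (a).

(b) By (F3) and Lemma~\ref{lem:reg}(a), $G_{O_-}1\le C/\tau$. The barrier estimate gives $G_{O_-}1\le C\beta/\tau$ outside $O_+$. The maximum principle then gives $(G_{O_-}-G_{O_+})1\le C\beta/\tau$ everywhere. The kernel of $G_{O_-}-G_{O_+}$ is symmetric and nonnegative, so Schur's test yields $\|G_{O_-}-G_{O_+}\|\le C\beta/\tau$.

Next let $O=O_\pm$, and recall that $\langle f,G_Of\rangle=\max_{u\in H^1_0(O)}(2\langle f,u\rangle-\|\nabla u\|^2)$ for real $f$. The maximizer satisfies $\|\nabla u\|\le CR\|f\|$, and
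\[
\|u\circ\Phi^{-1}-u\|\le C|s|R\|\nabla u\|,\qquad\|\nabla(u\circ\Phi^{-1})\|\le(1+C|s|)\|\nabla u\|.
\]
Hence $G_{\Phi(O)}\ge G_O-C|s|R^2$. The same holds with $O$ and $\Phi(O)$ exchanged. Since $\Phi(D)=D$, the claim follows from \eqref{eq:sand} and the monotonicity of $G_O$ in $O$.
\end{proof}

We can now determine the local shape of the Lifshitz tail.

\begin{prop}\label{prop:tail}
Let $D$ be a cube of side $\ell$ and $F(t)=\PP(\lambda(D)\le t)$. For every fixed $x\in\RR$,
\begin{equation}\label{eq:ratio}
\ell^{-d}F(\tau+x\delta)\sim\cN(\tau+x\delta)\sim\e^x\cN(\tau).
\end{equation}
Moreover, $\ln\cN(\tau)\sim-w$, and for large $R$
\begin{equation}\label{eq:potter}
\cN(\tau-x\delta)\le C\e^{-x/2}\cN(\tau)\qquad\text{for all }x\ge0.
\end{equation}
\end{prop}

\begin{proof}
Cover a large cube by translates of $D$ along a lattice of spacing $\ell-\sqrt\ell$. The IMS formula holds with error $C/\ell=o(\delta)$. The set $D^\omega$ has at most $C\ell^d$ eigenvalues below $1$. So \eqref{eq:irr} gives, for $t\le2^{1/d}\tau$,
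\begin{equation}\label{eq:brack}
\cN(t-C/\ell)\le(1+o(1))\,\ell^{-d}F(t)+C\e^{-R}\pi_R.
\end{equation}

Fix $x$ and $\varepsilon>0$, and put $s=-x/(dw)$. For $y\in\ZZ^d$, let $A_y$ be the event that $\lambda(D)\le\tau$, that $D$ is regular, and that $|z-y|\le R$. Let $A_y'=\Phi_s^y(A_y)$. By \eqref{eq:cov} and Lemma~\ref{lem:reg},
\[
\sum_y\PP(A_y')\sim\e^x\sum_y\PP(A_y)\sim\e^x\omega_dR^dF(\tau).
\]
Let $D'$ be the concentric cube of side $\ell+2$, which contains $\Phi_s^y(D)$. By Lemma~\ref{lem:def}(a), a configuration in $A_y'$ satisfies $\lambda(D')\le\tau+(x+\varepsilon)\delta$. Suppose that $D'$ is regular for this configuration, with center $z'$. By the spectral gap, the function $f$ of Lemma~\ref{lem:def} is then close to the ground state of $D'$, so $|y-z'|\le R+o(R)$. The configuration thus lies in at most $(1+o(1))\omega_dR^d$ of the sets $A'_y$. Any other configuration lies in at most $C\ell^d$ of them. With \eqref{eq:irr} we obtain
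\[
\PP\big(\lambda(D')\le\tau+(x+\varepsilon)\delta\big)\ge(\e^x-o(1))F(\tau).
\]
By \eqref{eq:super} and \eqref{eq:brack}, this implies
\[
\cN(\tau+(x+\varepsilon)\delta)\ge(\e^x-o(1))\,\cN(\tau-\varepsilon\delta).
\]

Regard $\tau$ as a function of $w$ and put $\mathcal M(w)=\cN(\tau(w))$. We have $\tau(w-x)=\tau+(x+o(1))\delta$, and $\varepsilon$ is arbitrary. Hence $\liminf_{w\to\infty}\mathcal M(w-x)/\mathcal M(w)\ge\e^x$ for every real $x$. Applying this also to $-x$ shows that the limit exists and equals $\e^x$. Together with \eqref{eq:super} and \eqref{eq:brack}, this proves \eqref{eq:ratio}. The remaining claims follow by iterating $\mathcal M(w+1)/\mathcal M(w)\to\e^{-1}$, since $\tau-x\delta\le\tau(w+x)$ by convexity.
\end{proof}

By Proposition~\ref{prop:tail} we can choose $R=R_N$, with corresponding $\tau_N,w_N,\delta_N$, such that $|\Lambda_N|\cN(\tau_N)\to1$. Then $w_N\sim\ln N$, and
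\begin{equation}\label{eq:deltaN}
\delta_N\sim\frac{2\lambda_*}{d}(\nu\omega_d)^{2/d}(\ln N)^{-1-2/d},\qquad\frac{\|\varphi\|_4^4R_N^{-d}}{\delta_N}\sim c_*(\ln N)^{2/d}.
\end{equation}

\begin{theorem}\label{thm:poisson}
Let $\xi_1<\xi_2<\dots$ be the points of a Poisson process on $\RR$ with intensity $\e^x\,\mathrm dx$. Then $((e_N^k-\tau_N)/\delta_N)_{k\ge1}$ converges to $(\xi_k)_{k\ge1}$ in the sense of finite-dimensional distributions. In particular, $(e_N^2-e_N^1)/\delta_N$ converges in law to a standard exponential variable.
\end{theorem}

\begin{proof}
Place $(1-o(1))|\Lambda_N|\ell^{-d}$ cubes of side $\ell$ in $\Lambda_N$, at mutual distance more than $2r$. We call them \emph{tiles}. Their lowest eigenvalues are independent and identically distributed. By \eqref{eq:ratio}, the rescaled values converge to the stated Poisson process.

The number of these values up to $t=\tau_N+x\delta_N$ is at most $\#\{k:e_N^k\le t\}$. The mean of the first number tends to $\e^x$. By \eqref{eq:super}, the mean of the second is at most $\e^x+o(1)$. So the two numbers coincide with probability tending to one.

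For the last claim, the $\e^{\xi_k}$ form a Poisson process of unit rate. Consequently
\begin{equation}\label{eq:renyi}
S_k=k(\xi_{k+1}-\xi_k),\quad k\ge1,\quad\text{are independent standard exponential variables.}\qedhere
\end{equation}
\end{proof}

\section{Addition energies}\label{sec:add}

We need to control how $\mu_n(D)$ depends on the obstacles. This requires the derivative of $E_n(D)$ to a precision that does not deteriorate with $n$. We first prove an abstract statement.

Let $D$ be a cube and let $v\ge0$ be bounded and even. Put $v_x=v(x-\cdot)$. For a compact operator $G\ge0$ on $L^2(D)$, let $h=G^{-1}$ be the operator with form domain $\operatorname{ran}G^{1/2}$, and let $\lambda(G)\le\lambda_2(G)$ be its two lowest eigenvalues. Define $E_n(G)$ and $\mu_n(G)$ from the bosonic Hamiltonian $H_n=\sum_jh_j+\sum_{i<j}v(x_i-x_j)$. Subscripts on operators indicate the particle on which they act.

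\begin{lemma}\label{lem:abs}
Fix $c_0>0$. Suppose that every $G$ on the segment between $G'$ and $G''$ satisfies
\[
\tau/2\le\lambda(G)\le2\tau,\qquad\lambda_2(G)-\lambda(G)\ge c_0\tau,\qquad\sup_x\|v_xG^{1/2}\|\le\theta\sqrt\tau/n_0.
\]
If $\theta$ is small enough, depending only on $c_0$, then for $1\le n\le n_0$
\[
\big|\mu_n(G'')-\mu_n(G')-\lambda(G'')+\lambda(G')\big|\le C\theta\tau^2\|G''-G'\|,
\]
where $C$ depends only on $c_0$.
\end{lemma}

\begin{proof}
By scaling we may take $\tau=1$. Add $\eta\Gamma$ to both operators, where $\Gamma\ge G'+G''$ is compact and injective. For small $\eta$ the hypotheses persist up to constant factors. The energies converge as $\eta\downarrow0$, by monotone convergence of forms. We may therefore assume that $h=(G'+tA)^{-1}$, with $A=G''-G'$, is an analytic family with fixed form domain and compact resolvent.

For all but finitely many $t$, we then have $\partial_tE_n=-n\langle h_1\Psi,A_1h_1\Psi\rangle$ for some ground state $\Psi$. Also $\partial_t\lambda=-\langle h\phi,Ah\phi\rangle$, where $\phi$ is the ground state of $h$. We shall construct unit vectors $u_n$, with $u_1=\phi$, such that for $2\le n\le n_0$
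\begin{gather}
\|h(u_n-\phi)\|\le C\theta,\qquad\|h(u_n-u_{n-1})\|\le C\theta/n,\label{eq:un}\\
n\langle h_1\Psi,A_1h_1\Psi\rangle=n\langle hu_n,Ahu_n\rangle+O(\theta^2\|A\|).\label{eq:claim}
\end{gather}
Subtracting \eqref{eq:claim} for $n$ and $n-1$ gives $|\partial_t(\mu_n-\lambda)|\le C\theta\|A\|$, which proves the lemma. Throughout, we use the hypothesis in the form $\|v_xf\|\le C\theta n_0^{-1}\|hf\|$.

\emph{Step 1: the Hartree state.} For a small bounded real potential $W$, let $u[W]$ be the normalized ground state of $h+W$ with $\langle\phi,u[W]\rangle>0$. Perturbation theory gives $\|h(u[W]-u[W'])\|\le C\|W-W'\|_\infty$. So $W\mapsto(n-1)\,v*|u[W]|^2$ is a contraction on a ball $\|W\|_\infty\le C\theta$, with Lipschitz constant $O(\theta)$. Its fixed point $W_n\ge0$ satisfies $\|W_n-W_{n-1}\|_\infty\le C\theta/n_0$. Hence $u_n=u[W_n]$ satisfies \eqref{eq:un}.

\emph{Step 2: $\mu_n\le\lambda+C\theta$.} Let $\Psi'$ be a ground state of $H_{n-1}$. Comparison with $\phi^{\otimes(n-1)}$ shows that the mean occupation $n'$ of $\phi$ in $\Psi'$ is at least $(1-C\theta)(n-1)$. The symmetrization of $\phi\otimes\Psi'$ thus has squared norm $(1+n')/n\ge1/2$. Moreover,
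\[
\|(H_n-E_{n-1}-\lambda)\,\phi\otimes\Psi'\|\le(n-1)\sup_x\|v_x\phi\|\le C\theta.
\]
Symmetrization commutes with $H_n$, so $E_n\le E_{n-1}+\lambda+C\theta$.

\emph{Step 3: excited particles.} We count excitations by projections, in the spirit of \cite{Pickl}. Put $u=u_n$, $P=|u\rangle\langle u|$ and $Q=1-P$. Let $\tilde v_x=v_x-\langle u,v_xu\rangle$ and $Y=\sum_{j\ge2}\tilde v_{x_1}(x_j)$. We claim that, for $\Theta$ symmetric in $x_2,\dots,x_n$,
\begin{equation}\label{eq:fluct}
\|Y\Theta\|\le C\theta\big(n^{-1/2}\|\Theta\|+\|h_2Q_2\Theta\|\big).
\end{equation}
Fix $x_1=x$. Since $P\tilde v_xP=0$, we have $\tilde v_x=\tilde v_xQ+B$, where $B=Q\tilde v_xP$ has norm at most $C\theta/n$. The terms $\tilde v_xQ$ are bounded by the triangle inequality. For the others, $\langle B_2\Theta,B_3\Theta\rangle=\langle B_2Q_3\Theta,B_3Q_2\Theta\rangle$ gives
\[
\Big\|\sum_{j\ge2}B_j\Theta\Big\|^2\le\|B\|^2\big(n\|\Theta\|^2+n^2\|Q_2\Theta\|^2\big).
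\]
Integrating over $x_1$ proves \eqref{eq:fluct}.

Let $e\ge\lambda$ be the lowest eigenvalue of $h+W_n$, and put $\tilde h=h+W_n-e$. Then
\[
H_n-E_n=\tilde h_1+Z+Y,
\]
where $Z=H_{n-1}-E_n+e$ acts on $x_2,\dots,x_n$. By Step 2, $Z\ge-C\theta$. On the range of $Q$ we have $\tilde h\ge c$ and $\|hf\|\le C\|\tilde hf\|$. As $\tilde h_1$ and $Z$ commute, the equation $(\tilde h_1+Z)Q_1\Psi=-Q_1Y\Psi$ gives $\|h_1Q_1\Psi\|\le C\|Y\Psi\|$. For small $\theta$, this and \eqref{eq:fluct} imply
\begin{equation}\label{eq:exc}
\|h_1Q_1\Psi\|+\|Y\Psi\|\le C\theta n^{-1/2}.
\end{equation}

\emph{Step 4: the cross term.} Write $P_1\Psi=u\otimes\Xi$, and let $\zeta=Q\gamma u/n$, where $\gamma$ is the one-particle density matrix of $\Psi$. Let $f\perp u$ be a unit vector in the domain of $h$, and let $T=|f\rangle\langle u|$. The identity $\langle\Psi,[H_n,T_1]\Psi\rangle=0$ reads
\[
\langle\zeta,\tilde hf\rangle=\langle T_1^*\Psi,Y\Psi\rangle-\langle Q_1\Psi,Y(f\otimes\Xi)\rangle-\langle u\otimes\Xi,Y(f\otimes\Xi)\rangle.
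\]
Since $\|T_1^*\Psi\|\le\|Q_1\Psi\|$, the first two terms are $O(\theta^2/n)$ by \eqref{eq:fluct} and \eqref{eq:exc}. The third inner product equals $(n-1)\langle\Xi,b(x_2)\Xi\rangle$, where
\[
b(y)=\int\overline{u(x)}f(x)\tilde v_x(y)\,\mathrm dx,\qquad\|b\|_\infty\le C\theta/n,\qquad\langle u,bu\rangle=0.
\]
Now
\[
\langle\Xi,b(x_2)\Xi\rangle=n^{-1}\tr(b\gamma)-\langle Q_1\Psi,b(x_2)Q_1\Psi\rangle.
\]
Decomposing $\gamma$ with $P$ and $Q$ bounds this in modulus by $2\|b\|_\infty(\|\zeta\|+\|Q_1\Psi\|^2)$. Altogether $\|\tilde h\zeta\|\le C\theta\|\zeta\|+C\theta^2/n$, and hence $\|h\zeta\|\le C\theta^2/n$. Finally,
\[
\langle h_1\Psi,A_1h_1\Psi\rangle=\|\Xi\|^2\langle hu,Ahu\rangle+2\operatorname{Re}\langle hu,Ah\zeta\rangle+\langle h_1Q_1\Psi,A_1h_1Q_1\Psi\rangle.
\]
By \eqref{eq:exc}, $\|\Xi\|^2=1-O(\theta^2/n)$, and \eqref{eq:claim} follows.
\end{proof}

For the rest of this section let $v=\kappa V$, with $V$ as in (V) and $\kappa R^2\to0$. Put
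\[
n_0=\lceil R^{-5/3}/\kappa\rceil,\qquad I=\|v\|_1\|\varphi\|_4^4R^{-d},\qquad\text{so that }n_0I\asymp R^{1/3}\delta.
\]
Suppose that $f\in H^1(\RR^d)$ satisfies $\|\nabla f\|^2\ge\tau\|f\|^2/2$. The one-dimensional inequality $\sup|f|^2\le2\|f\|\|f'\|$ gives
\begin{equation}\label{eq:sob}
\int_{B_{r_0}(x)}|f|^2\le C\|f\|\|\nabla f\|\le CR\|\nabla f\|^2.
\end{equation}

\begin{prop}\label{prop:add}
Let $D$ be a box and $1\le n\le n_0$.
\begin{enumerate}[(a)]
\item If $D$ is regular, then $E_n(D)=n\lambda(D)+(1+o(1))\binom n2I$, uniformly in $n$.
\item For large $R$ and every interval $J$,
\[
\PP\big(D\text{ is regular},\ B_{4R}(z)\subset D,\ \mu_n(D)\in J\big)\le R^C|J|.
\]
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $h$ be the Dirichlet Laplacian on $D^\omega$, with ground state $\phi$. Put $P=|\phi\rangle\langle\phi|$ and $Q=1-P$. By Lemma~\ref{lem:reg}(b) and (F1), $I'=\int\phi^2(v*\phi^2)\sim I$. The trial state $\phi^{\otimes n}$ gives the upper bound. For $n\ge2$, a ground state $\Psi$ therefore satisfies
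\[
cn\|h_1^{1/2}Q_1\Psi\|^2+\tbinom n2\|v(x_1-x_2)^{1/2}\Psi\|^2\le E_n(D)-n\lambda(D)\le\tbinom n2I'.
\]
So $\|h_1^{1/2}Q_1\Psi\|^2\le Cn_0I=o(\tau)$, and $\|P_1P_2\Psi\|\to1$. By \eqref{eq:sob},
\[
\|v(x_1-x_2)^{1/2}(1-P_1P_2)\Psi\|^2\le C\kappa Rn_0I=o(I).
\]
Hence $\|v(x_1-x_2)^{1/2}\Psi\|^2\sim I$, which gives the lower bound.

(b) We may assume that $|J|>0$. The center has at most $C\ell^d$ possible values. Fix one value $z$, and let $A$ be the corresponding part of the event. Take $\omega\in A$ and $0<s\le R^{-d}$, and let $\omega_s=\Phi_s^z(\omega)$.

By Lemma~\ref{lem:def}, passing from $\omega$ to $\omega_s$ lowers $\lambda(D)$ by at least $3s\tau/2$. It changes the inverse Laplacian by at most $Cs/\tau$ in norm. The spectral hypotheses of Lemma~\ref{lem:abs} thus hold along the segment between the two inverses. The last hypothesis holds at the endpoints with $\theta=CR^{-1/6}$, by \eqref{eq:sob}. It extends to the segment because $\|v_xG^{1/2}\|^2=\|v_xGv_x\|$ is convex in $G$. We conclude that $\mu_n(D)$ decreases by at least $s\tau$.

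Let $s_1=2|J|/\tau$. By the flow property, the sets $\Phi^z_{ks_1}(A)$ with $0\le k\le R^{-d}/s_1$ are pairwise disjoint. By \eqref{eq:cov} and Lemma~\ref{lem:reg}(c), each has probability at least $c\,\PP(A)$. So $\PP(A)\le CR^ds_1$.
\end{proof}

\section{Proof of Bose--Einstein condensation}\label{sec:bec}

In this section $v\ge0$ is arbitrary. We begin with two inequalities for $\mu_n$. The first is a version of the Schr\"odinger inequality of \cite{HO}. The second uses Dyson's nearest-neighbor trial function \cite{Dyson}.

\begin{lemma}\label{lem:mu}
\begin{enumerate}[(a)]
\item For a ground state $\Psi$ of $H_n$ and a real bounded Lipschitz function $f$,
\begin{equation}\label{eq:onep}
\tr\big[(-\Delta-\mu_n)f\gamma f\big]+\sum_{i\ne j}\langle\Psi,f(x_i)^2v(x_i-x_j)\Psi\rangle\le\int|\nabla f|^2\varrho.
\end{equation}
\item Let $\phi\ge0$ be a normalized ground state of $O^\omega$, where $O\subset\Lambda_N$. Let $\varrho'$ be the density of a ground state $\Psi'$ of $H_{n-1}$. For $f$ as in \eqref{eq:alpha}, put $\hat v=2|\nabla f|^2+vf^2$. If the denominator is positive, then
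\begin{equation}\label{eq:muup}
\mu_n\le\lambda(O)+\frac{\int(\hat v*\phi^2)\varrho'}{1-n\|\phi\|_\infty^2\int(1-f^2)}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply \eqref{eq:gsr} with $F=f(x_1)$, and use $H_n\ge-\Delta_1+\sum_{j\ge2}v(x_1-x_j)+E_{n-1}$.

For (b), take the trial state $F\,\phi\otimes\Psi'$ with $F=\min_{j\ge2}f(x_1-x_j)$. Apply \eqref{eq:gsr} to the eigenfunction $\phi\otimes\Psi'$ of $-\Delta_1+H_{n-1}$. The claim follows from
\[
|\nabla F|^2+F^2\sum_{j\ge2}v(x_1-x_j)\le\sum_{j\ge2}\hat v(x_1-x_j),\qquad F^2\ge1-\sum_{j\ge2}\big(1-f(x_1-x_j)^2\big).\qedhere
\]
\end{proof}

We next identify the regions that carry the particles. Let $R=R(N)\to\infty$ be such that
\[
K=|\Lambda_N|\,\cN(\tau)
\]
stays bounded away from zero. Then $R^d\le C\ln N$. Fix $M>0$ and put $\bar\mu=\tau+M\delta$.

For $y\in\ell\ZZ^d$, let $D_y^-\subset D_y\subset D_y^+$ be the open cubes centered at $y$ with half-sides $\ell$, $5\ell$ and $20\ell$. A site $y$ is \emph{active} if $D_y^-$ meets $\Lambda_N$ and $\lambda(D_y^-)\le\bar\mu+\delta$. An active site is \emph{good} if
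\[
D_y^+\subset\Lambda_N,\qquad D_y\text{ is regular},\qquad\lambda_2(D_y^+)>2^{1/d}\tau,\qquad\lambda(D_y)\ge\tau-R^{1/4}\delta.
\]
Otherwise it is \emph{bad}. For a good site, the min-max principle gives
\begin{equation}\label{eq:shell}
\lambda\big(D_y^+\setminus\overline{D_y^-}\big)>2^{1/d}\tau.
\end{equation}
So the distance between two good sites, in the supremum norm, is either at most $2\ell$ or more than $19\ell$.

Let $\cY$ be a maximal family of good sites with mutual distances larger than $2\ell$. For $y\in\cY$ put $\lambda_y=\lambda(D_y)$, and let $\phi_y$ be the corresponding ground state. By the spectral gap, $\phi_y$ is $o(1)$-close to a ground state of $D_y^-$. In particular, the center $z$ of $D_y$ satisfies $B_{4R}(z)\subset D_y$. Let $\Pi$ be the projection onto the span of the $\phi_y$, and put $\gamma_{yy'}=\langle\phi_y,\gamma\phi_{y'}\rangle$ and $m_y=\int_{D_y}\varrho$.

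\begin{lemma}\label{lem:loc}
\begin{enumerate}[(a)]
\item With probability tending to one, there are at most $K\e^{-R^{1/5}}$ bad sites.
\item Every ground state of $H_n$ with $n\le N$ and $\mu_n\le\bar\mu$ satisfies
\[
\tr(1-\Pi)\gamma\le o(N)+\sum_{y\text{ bad}}\int_{D_y^-}\varrho.
\]
If $y\in\cY$ and $\lambda_y\ge\mu_n+\eta\delta$ for a fixed $\eta>0$, then $\gamma_{yy}=o(m_y)$.
\item Let $R=R_N$. Then $|\cY|$ is tight. Order $\cY$ so that $\lambda_{y_1}\le\lambda_{y_2}\le\dots$, and put $\lambda_{y_k}=\infty$ for $k>|\cY|$. With probability tending to one there are no bad sites, and
\begin{equation}\label{eq:ident}
\min(\lambda_{y_k},\bar\mu+\delta)-C\ell^{-2}\le e_N^k\le\lambda_{y_k}\qquad\text{for all }k.
\end{equation}
For fixed $k$, on the event $e_N^k\le\bar\mu$, we have $|\langle\phi_{y_k},\phi_N^k\rangle|\to1$ in probability.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:super} and \eqref{eq:ratio}, a site is active with probability at most $C\ell^d\cN(\tau)$. The condition $D_y^+\subset\Lambda_N$ fails for a fraction at most $\e^{-cR^d}$ of the $O(|\Lambda_N|\ell^{-d})$ relevant sites. By \eqref{eq:irr} and \eqref{eq:potter}, a site is active and violates one of the other conditions with probability at most $C\e^{-R^{1/4}/2}\ell^d\cN(\tau)$. The claim follows from Markov's inequality.

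(b) Choose $\chi_y$ supported in $D_y^-$ with $\sum_y\chi_y^2=1$ and $\sum_y|\nabla\chi_y|^2\le C\ell^{-2}$. Summing \eqref{eq:onep} with $f=\chi_y$ over the sites that are not active gives
\[
\sum_{y\text{ not active}}\int\chi_y^2\varrho\le CN\ell^{-2}/\delta=o(N).
\]
For $y\in\cY$ choose $0\le f_y\le1$, supported in $D_y$, with $f_y=1$ on $\{|x-y|_\infty\le3\ell\}$ and $|\nabla f_y|\le1/\ell$. The sets $\{f_y=1\}$ cover the cubes $D^-_{y'}$ of all good sites. By \eqref{eq:onep} and the spectral gap,
\[
(\lambda_y-\mu_n)\int f_y^2\varrho+c\tau\Big(\int f_y^2\varrho-\langle f_y\phi_y,\gamma f_y\phi_y\rangle\Big)\le\ell^{-2}m_y.
\]
We have $\mu_n-\lambda_y\le o(\tau)$ and $\|f_y\phi_y-\phi_y\|=o(1)$. So $\gamma_{yy}=\int f_y^2\varrho+o(m_y)$, uniformly in $y$. Summing over $\cY$ proves the first claim. The second follows from the same inequality, since $\ell^{-2}=o(\delta)$.

(c) The mean number of active sites is bounded, and by (a) there are no bad sites with probability tending to one. The upper bound in \eqref{eq:ident} is Dirichlet monotonicity. For the lower bound, use the IMS formula for the partition obtained by merging the $\chi_{y'}^2$ of the good sites near each $y\in\cY$.

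The orthonormal functions $\phi_{y_1},\dots,\phi_{y_k}$ thus have energies within $o(\delta)$ of $e_N^1,\dots,e_N^k$. By Theorem~\ref{thm:poisson}, the gaps between $e_N^1,\dots,e_N^{k+1}$ are of order $\delta$ in probability. The last claim follows by induction on $k$.
\end{proof}

\begin{theorem}[BEC]\label{thm:bec}
Let $v_N:\RR^d\to[0,\infty]$ be even and measurable, and suppose that
\[
\limsup_{N\to\infty}c_*N\alpha(v_N)(\ln N)^{2/d}\le g<\infty.
\]
Then for every $\zeta>0$,
\[
\liminf_{N\to\infty}\PP\big(\langle\phi_N^1,\gamma_N\phi_N^1\rangle\ge(1-\zeta)N\big)\ge\e^{-g}.
\]
\end{theorem}

\begin{proof}
Take $R=R_N$, and choose $f$ that attains \eqref{eq:alpha} up to $N^{-2}$. By \eqref{eq:deltaN},
\[
N\|\hat v\|_1\|\varphi\|_4^4R^{-d}\le(g+o(1))\delta.
\]
By (F1), the denominator in \eqref{eq:muup} tends to one whenever $\lambda(O)\le2\tau$. Taking $O=\Lambda_N$ gives $\mu_n\le e_N^1+C\delta$ for all $n\le N$. Given $\varepsilon>0$, Theorem~\ref{thm:poisson} allows us to fix $M$ such that, with probability at least $1-\varepsilon$ for large $N$, we have $e_N^1\le\bar\mu$ and $\mu_n\le\bar\mu$ for all $n\le N$. We work on this event and assume that there are no bad sites.

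By Lemma~\ref{lem:loc}(b), the density matrix $\gamma'$ of a ground state of $H_{N-1}$ differs from $\Pi\gamma'\Pi$ by $o(N)$ in trace norm. The $\phi_y$ have disjoint supports, so $\varrho'=\sum_y\gamma'_{yy}\phi_y^2+o(N)$ in $L^1$. Young's inequality, Lemma~\ref{lem:reg}(b) and (F1) give
\[
\int(\hat v*\phi_{y_1}^2)\,\phi_y^2\le\|\hat v\|_1\|\phi_{y_1}\|_4^2\|\phi_y\|_4^2=(1+o(1))\|\hat v\|_1\|\varphi\|_4^4R^{-d}.
\]
Also $\|\hat v*\phi_{y_1}^2\|_\infty\le C\|\hat v\|_1R^{-d}$. So \eqref{eq:muup} with $O=D_{y_1}$, together with \eqref{eq:ident}, yields
\[
\mu_N\le e_N^1+(g+o(1))\delta.
\]

Fix $\eta>0$. By Theorem~\ref{thm:poisson}, the event $e_N^2-e_N^1\ge(g+2\eta)\delta$ has probability tending to $\e^{-g-2\eta}$. On this event $\lambda_{y_k}\ge\mu_N+\eta\delta$ for all $k\ge2$. Lemma~\ref{lem:loc}(b) then gives $\gamma_{y_1y_1}=N-o(N)$, and Lemma~\ref{lem:loc}(c) allows us to replace $\phi_{y_1}$ by $\phi_N^1$. It remains to let $\varepsilon,\eta\to0$.
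\end{proof}

\section{Proof of fragmentation and of the absence of condensation}\label{sec:frag}

We come to the main result.

\begin{theorem}[Sharp threshold]\label{thm:main}
Assume \textup{(V)}, and suppose that $g_N\to g\in[0,\infty]$.
\begin{enumerate}[(i)]
\item Let $g<\infty$. Cut $[0,1]$ at the points of a Poisson process of intensity $g$. Let $p_1\ge p_2\ge\dots$ be the lengths of the pieces, followed by zeros. Then
\[
(n_N^k/N)_{k\ge1}\longrightarrow(p_k)_{k\ge1}\qquad\text{in law, as random summable sequences.}
\]
For $g>0$, define $t_N$ by $\sum_k(t_N-e_N^k)_+=g\delta_N$. Then, in probability,
\begin{equation}\label{eq:tracenorm}
\tr\Big|\frac{\gamma_N}{N}-\sum_k\frac{(t_N-e_N^k)_+}{g\delta_N}\,|\phi_N^k\rangle\langle\phi_N^k|\Big|\longrightarrow0.
\end{equation}
\item Let $g=\infty$. Then $n_N^1/N\to0$ in probability.
\end{enumerate}
\end{theorem}

\begin{proof}
The case $g=0$ follows from Theorem~\ref{thm:bec}. So let $g>0$, and write $\kappa=\kappa_N$. Let $\Psi$ be a ground state of $H_N$, let $\gamma=\gamma_N$, and let $\langle\cdot\rangle$ denote expectation in $\Psi$.

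\emph{Step 1: the scale and the addition energies.} If $g<\infty$, take $R=R_N$. If $g=\infty$, use Proposition~\ref{prop:tail} to choose $R\to\infty$ with $\cN(\tau)\sim\kappa R^2$. In both cases
\begin{equation}\label{eq:scale}
\ln(1/\kappa)\sim w,\qquad K\asymp\kappa NR^2,\qquad NI\asymp K\delta.
\end{equation}
If $g<\infty$, then $K\to1$ and $NI\sim g\delta$. If $g=\infty$, then $K\to\infty$. Indeed, $K\ge N^{1/2}$ for large $N$ when $\kappa\ge N^{-1/2}$, and $K\ge cg_N$ otherwise. Put $\sigma=\exp(-R^{d+1})$. By \eqref{eq:scale}, $\sigma$ is smaller than every fixed power of $\kappa$ and of $1/R$.

Fix $\varepsilon>0$. The number of tiles with lowest eigenvalue at most $\tau+M'\delta$ is binomial with mean $(\e^{M'}+o(1))K$. For a large fixed $M'$, it is at least $K$ with probability at least $1-\varepsilon$. The squares of the ground states of these tiles sum to at most $CR^{-d}$ pointwise. Averaging \eqref{eq:muup} with $f=1$ over them gives
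\[
\mu_n\le\tau+M'\delta+C\kappa NR^{-d}/K\le\bar\mu\qquad\text{for all }n\le N,
\]
if $M$ is fixed large enough. If $g<\infty$ we also take $M\ge M'+g+1$. We work on this event and on the event of Lemma~\ref{lem:loc}(a). At the end we let $\varepsilon\to0$.

\emph{Step 2: local bounds.} Divide $\RR^d$ into cubes $q$ of a fixed side, so small that $V(x-x')\ge c$ for $x,x'\in q$. Let $n_q$ be the number of particles in $q$. Apply \eqref{eq:onep} to a bump function that equals $1$ on $q$. This gives
\[
\kappa\langle n_q(n_q-1)\rangle\le C\max_{q'}\langle n_{q'}\rangle.
\]
Taking the maximum over $q$ yields $\langle n_q^2\rangle\le C\kappa^{-2}$. So the number $n_D$ of particles in any box $D$ satisfies
\begin{equation}\label{eq:local}
\langle n_D^2\rangle^{1/2}\le C\ell^d/\kappa.
\end{equation}
The bad sites therefore carry mass at most $CK\e^{-R^{1/5}}\ell^d/\kappa=o(N)$. By Lemma~\ref{lem:loc}(b),
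\begin{equation}\label{eq:Pi}
\tr(1-\Pi)\gamma=o(N),\qquad\text{and hence}\qquad\tr|\gamma-\Pi\gamma\Pi|=o(N).
\end{equation}

Next we prove an Agmon-type bound. For $y\in\cY$ and a large fixed $L$, let
\[
f=\e^{\psi/(LR)}-1,\qquad\psi(x)=\big(4\ell-\big||x-y|_\infty-5\ell\big|\big)_+.
\]
By \eqref{eq:onep} and \eqref{eq:shell}, $c\tau\int f^2\varrho\le(LR)^{-2}\int_{D_y^+}(f+1)^2\varrho$. For large $L$ this gives $\int f^2\varrho\le\int_{D_y^+}\varrho$. Since $\ell/R=R^{d+2}$, we conclude from \eqref{eq:local} that
\begin{equation}\label{eq:collar}
\int_{\operatorname{dist}(x,\partial D_y)\le3r_0}\varrho\le\sigma^4.
\end{equation}

\emph{Step 3: particle numbers.} Let $\cZ\subset\cY$ have at most $R$ elements. Let $O$ be the set of points of $\Lambda_N$ at distance more than $r_0$ from $\bigcup_{y\in\cZ}D_y$. For $\mathbf n=(n_y)_{y\in\cZ}$ with $|\mathbf n|=\sum_yn_y\le N$, put
\[
E(\mathbf n)=\sum_{y\in\cZ}E_{n_y}(D_y)+E_{N-|\mathbf n|}(O).
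\]
Particles in different parts do not interact, so $E(\mathbf n)\ge E_N$. Call $\mathbf n$ \emph{low} if $E(\mathbf n)\le E_N+\sigma$. Let $\Psi^\flat$ be the restriction of $\Psi$ to the configurations whose particle numbers in the cubes $D_y$, $y\in\cZ$, are not low. We claim that
\begin{equation}\label{eq:low}
\|\Psi^\flat\|\le\sigma.
\end{equation}
Let $0\le f\le1$ be a function with $|\nabla f|\le C$ that vanishes within distance $2r_0$ of $\bigcup_{y\in\cZ}\partial D_y$ and equals $1$ beyond distance $3r_0$. Put $F=\prod_jf(x_j)$. By \eqref{eq:collar} and \eqref{eq:gsr},
\[
\|\Psi-F\Psi\|^2\le R\sigma^4,\qquad\langle F\Psi,(H_N-E_N)F\Psi\rangle\le CR\sigma^4.
\]
The form of $H_N$ at $F\Psi$ is a sum over the values of $\mathbf n$. Each part has energy at least $E(\mathbf n)$ times its squared norm. Hence $\|\Psi^\flat\|^2\le CR\sigma^3$, which proves \eqref{eq:low}.

If $\mathbf n$ is low and $y\in\cZ$, then
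\[
E_{n_y}(D_y)+E_{N-n_y}\le E(\mathbf n)\le E_{N-n_y}+n_y\bar\mu+\sigma.
\]
So $E_{n_y}(D_y)\le n_y(\bar\mu+\delta)$ whenever $n_y\ge1$. Averaging over subsets of the particles shows that $E_n(D_y)/n$ is nondecreasing in $n$, because $v\ge0$. Moreover, $n_0I\asymp R^{1/3}\delta\gg\bar\mu+\delta-\lambda_y$. Proposition~\ref{prop:add}(a), applied to $\min(n_y,n_0)$, therefore gives
\begin{equation}\label{eq:ny}
n_y\le1+3(\bar\mu+\delta-\lambda_y)/I<n_0.
\end{equation}

\emph{Step 4: absence of coherence.} Call distinct sites $y,y'\in\cY$ \emph{resonant} if
\[
|\mu_n(D_y)-\mu_{n'}(D_{y'})|\le\sigma\qquad\text{for some }1\le n,n'\le n_0.
\]
For fixed lattice sites at distance more than $19\ell$, the two boxes are independent. Condition on the second and apply Proposition~\ref{prop:add}(b) to the first. This shows that the mean number of resonant pairs is at most $CN^2n_0^2R^C\sigma$. With probability tending to one, there are thus at most $N^2\sqrt\sigma$ of them. For such a pair we use the bound $|\gamma_{yy'}|\le C\ell^d/\kappa$ from \eqref{eq:local}.

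Now let $y,y'$ not be resonant, and take $\cZ=\{y,y'\}$. We have $\gamma_{yy'}=\langle\Psi,T\Psi\rangle$ with $T=\sum_j(|\phi_{y'}\rangle\langle\phi_y|)_j$. The operator $T$ changes the particle numbers $(n,n')$ into $(n-1,n'+1)$, and
\[
E(n,n')-E(n-1,n'+1)=\mu_n(D_y)-\mu_{n'+1}(D_{y'}).
\]
By \eqref{eq:ny} and the absence of resonance, the two pairs cannot both be low. Hence $\Psi-\Psi^\flat$ is orthogonal to $T(\Psi-\Psi^\flat)$. Both $\|T\Theta\|$ and $\|T^*\Theta\|$ are at most $\|(n_{D_y}+n_{D_{y'}})\Theta\|$ for symmetric $\Theta$. So \eqref{eq:local} and \eqref{eq:low} give $|\gamma_{yy'}|\le C\sigma\ell^d/\kappa$. Since $|\cY|\le CN$, we obtain
\begin{equation}\label{eq:offdiag}
\sum_{y\ne y'}|\gamma_{yy'}|^2\le C\ell^{2d}\kappa^{-2}N^2\sqrt\sigma=o(N^2).
\end{equation}

\emph{Step 5: the case $g=\infty$.} By \eqref{eq:Pi} and \eqref{eq:offdiag}, $n_N^1\le\max_ym_y+o(N)$. By \eqref{eq:super} and \eqref{eq:potter},
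\[
\PP\big(e_N^1\le\tau-\sqrt K\,\delta\big)\le CK\e^{-\sqrt K/2}\to0.
\]
Outside this event, apply Step 3 with $\cZ=\{y\}$. Since $\lambda_y\ge e_N^1$, the bounds \eqref{eq:local}, \eqref{eq:low}, \eqref{eq:ny} and \eqref{eq:scale} give
\[
m_y\le2+3(M+1+\sqrt K)\,\delta/I\le2+CN/\sqrt K=o(N).
\]
This proves (ii).

\emph{Step 6: the case $0<g<\infty$.} Now $N\le n_0$. The variables $|\cY|$ and $\max_y|x_y|$, where $x_y=(\lambda_y-\tau)/\delta$, are tight. We may therefore assume that they are bounded, and take $\cZ=\cY$ in Step 3. With $q_y=n_y/N$, Proposition~\ref{prop:add}(a) gives
\[
\sum_yE_{n_y}(D_y)=|\mathbf n|\tau+N\delta\Big(\sum_y\big(x_yq_y+\tfrac g2q_y^2\big)+o(1)\Big).
\]
A low $\mathbf n$ minimizes the left side, up to $\sigma$, among all tuples with the same $|\mathbf n|$. By \eqref{eq:Pi} and \eqref{eq:low}, with $|\Psi|^2$-probability $1-o(1)$ the tuple $\mathbf n$ is low and $\sum_yq_y=1-o(1)$.

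The function of $(q_y)$ above is uniformly convex. Its minimizer on the simplex is $(x-x_y)_+/g$, where $x$ is determined by $\sum_y(x-x_y)_+=g$. It follows that
\[
m_y/N=(x-x_y)_+/g+o(1).
\]
By \eqref{eq:Pi}, $\gamma_{yy}=m_y+o(N)$. Since $t_N\le e_N^1+g\delta\le\bar\mu-\delta$, Lemma~\ref{lem:loc}(c) allows us to replace $\lambda_{y_k}$ and $\phi_{y_k}$ by $e_N^k$ and $\phi_N^k$. With \eqref{eq:Pi} and \eqref{eq:offdiag}, this proves \eqref{eq:tracenorm}.

By Theorem~\ref{thm:poisson}, $(n_N^k/N)_k$ therefore converges in law to
\[
p_k=(x-\xi_k)_+/g,\qquad\text{where }\sum_k(x-\xi_k)_+=g.
\]
It remains to identify this law. With $S_k$ as in \eqref{eq:renyi}, we have $p_{k+1}>0$ exactly when
\[
\sum_{j\le k}(\xi_{k+1}-\xi_j)=S_1+\dots+S_k<g.
\]
So the number $J$ of positive $p_k$ is one plus a Poisson variable of mean $g$. Given $J$, the vector
\[
\big(k(p_k-p_{k+1})\big)_{k\le J}=\Big(\frac{S_1}g,\dots,\frac{S_{J-1}}g,\,1-\frac{S_1+\dots+S_{J-1}}g\Big)
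\]
is uniform on the simplex. The linear map $p\mapsto(k(p_k-p_{k+1}))_k$ is a bijection from the decreasing probability vectors of length $J$ onto the simplex. Hence $(p_k)_{k\le J}$ is uniform among these vectors. This is the law of the ranked spacings of $J-1$ independent uniform points in $[0,1]$, which completes the proof.
\end{proof}

\begin{remark}
For $g<\infty$, Theorem~\ref{thm:main} gives
\[
\lim_{\zeta\downarrow0}\lim_{N\to\infty}\PP\big(n_N^1\ge(1-\zeta)N\big)=\e^{-g}.
\]
So Theorem~\ref{thm:bec} is optimal, and the unspecified relation between coupling and probability in \cite[Theorem 4.2(i)]{BKP} is now exact. Passing to subsequences, we see that under \textup{(V)}, $n_N^1/N\to1$ in probability if and only if $g_N\to0$, and $n_N^1/N\to0$ in probability if and only if $g_N\to\infty$. In contrast to \cite{KP,BKPS}, the second statement makes no assumption on the localization of the one-particle state.
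\end{remark}

\begin{remark}
Theorem~\ref{thm:bec} remains valid if one adds to $v_N$ an even nonnegative potential with supremum $o(N^{-1}(\ln N)^{-1-2/d})$. Indeed, this changes the upper bounds on $\mu_n$ by $o(\delta_N)$. The theorem therefore also covers the alternative hypothesis in \cite[Theorem 1(i)]{BKPS}.
\end{remark}

\begin{remark}
Two questions remain open. First, for singular potentials such as hard spheres we have proved only the lower bound $\e^{-g}$ on the probability of complete BEC, and not the converse. Second, for $v_N=\kappa V$ with $\kappa$ independent of $N$, Theorem~\ref{thm:main}(ii) and a diagonal argument give
\[
\lim_{\kappa\downarrow0}\limsup_{N\to\infty}\EE\,[n_N^1/N]=0.
\]
We have not shown that the condensate fraction vanishes exactly for a small fixed $\kappa>0$.
\end{remark}

{\small
\begin{thebibliography}{BKPS26}
\bibitem[BC09]{BC} M.~van den Berg and T.~Carroll, \emph{Hardy inequality and $L^p$ estimates for the torsion function}, Bull. Lond. Math. Soc. \textbf{41} (2009), 980--986.
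\bibitem[BDV15]{BDV} L.~Brasco, G.~De~Philippis, and B.~Velichkov, \emph{Faber--Krahn inequalities in sharp quantitative form}, Duke Math. J. \textbf{164} (2015), 1777--1831.
\bibitem[BK16]{BK} M.~Biskup and W.~K\"onig, \emph{Eigenvalue order statistics for random Schr\"odinger operators with doubly-exponential tails}, Comm. Math. Phys. \textbf{341} (2016), 179--218.
\bibitem[BKP23]{BKP} C.~Boccato, J.~Kerner, and M.~Pechmann, \emph{On Bose--Einstein condensation in interacting Bose gases in the Kac--Luttinger model}, arXiv:2312.14357.
\bibitem[BKPS26]{BKPS} C.~Boccato, J.~Kerner, M.~Pechmann, and W.~Spitzer, \emph{Existence and absence of Bose--Einstein condensation in the interacting random Kac--Luttinger model}, arXiv:2606.30277.
\bibitem[Dys57]{Dyson} F.~J. Dyson, \emph{Ground-state energy of a hard-sphere gas}, Phys. Rev. \textbf{106} (1957), 20--26.
\bibitem[FNP08]{FNP} G.~M. Falco, T.~Nattermann, and V.~L. Pokrovsky, \emph{Weakly interacting Bose gas in a random environment}, arXiv:0811.1269.
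\bibitem[GS13]{GS} P.~Grech and R.~Seiringer, \emph{The excitation spectrum for weakly interacting bosons in a trap}, Comm. Math. Phys. \textbf{322} (2013), 559--591.
\bibitem[HH77]{HO} M.~Hoffmann-Ostenhof and T.~Hoffmann-Ostenhof, \emph{``Schr\"odinger inequalities'' and asymptotic behavior of the electron density of atoms and molecules}, Phys. Rev. A \textbf{16} (1977), 1782--1785.
\bibitem[KL73]{KL} M.~Kac and J.~M. Luttinger, \emph{Bose--Einstein condensation in the presence of impurities}, J. Math. Phys. \textbf{14} (1973), 1626--1628; part II, \textbf{15} (1974), 183--186.
\bibitem[KM09]{KM} F.~Klopp and B.~Metzger, \emph{The Gross--Pitaevskii functional with a random background potential and condensation in the single particle ground state}, arXiv:0910.2896.
\bibitem[KP23]{KP} J.~Kerner and M.~Pechmann, \emph{Bose--Einstein condensation for particles with repulsive short-range pair interactions in a Poisson random external potential in $\RR^d$}, J. Appl. Probab. \textbf{60} (2023).
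\bibitem[L+07]{Lug} P.~Lugan et al., \emph{Ultracold Bose gases in 1D disorder: from Lifshits glass to Bose--Einstein condensate}, Phys. Rev. Lett. \textbf{98} (2007), 170403.
\bibitem[LS02]{LS} E.~H. Lieb and R.~Seiringer, \emph{Proof of Bose--Einstein condensation for dilute trapped gases}, Phys. Rev. Lett. \textbf{88} (2002), 170409.
\bibitem[Pic11]{Pickl} P.~Pickl, \emph{A simple derivation of mean field limits for quantum systems}, Lett. Math. Phys. \textbf{97} (2011), 151--164.
\bibitem[SYZ12]{SYZ} R.~Seiringer, J.~Yngvason, and V.~A. Zagrebnov, \emph{Disordered Bose Einstein condensates with interaction in one dimension}, arXiv:1207.7054.
\bibitem[Szn98]{Szn98} A.-S. Sznitman, \emph{Brownian motion, obstacles and random media}, Springer, 1998.
\bibitem[Szn23]{Szn23} A.-S. Sznitman, \emph{On the spectral gap in the Kac--Luttinger model and Bose--Einstein condensation}, Stochastic Process. Appl. \textbf{166} (2023), 104197.
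\end{thebibliography}}

\end{document}
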